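\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\Wone}{\mathrm{W}[1]}
\newcommand{\defproblem}[3]{%
  \begin{center}\fbox{\parbox{0.92\textwidth}{%
  #1\\[2pt]\textbf{Input:} #2\\[2pt]\textbf{Question:} #3}}
  \end{center}}

\title{Ruling Out Subexponential Parameterized Algorithms for\\
Directed Feedback Vertex Set and Multicut Without ETH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Directed Feedback Vertex Set} asks whether a directed graph can be made acyclic by deleting $k$ vertices. \textsc{Multicut} asks whether given pairs of vertices in an undirected graph can be separated by deleting $k$ edges or vertices. The exponential dependence on $k$ in the algorithms for these problems used to be justified by the Exponential Time Hypothesis. Its recent refutation led to $2^{o(k)}n^{O(1)}$-time algorithms for \textsc{Vertex Cover} and undirected \textsc{Feedback Vertex Set}, and reopened the question for the two problems above. We show that neither has such an algorithm unless $\FPT=\Wone$. The proof reduces $K$-\textsc{Clique} on $n$ vertices to instances with $k=O(K\log n)$. It therefore also gives explicit bases: under the Clique Hypothesis, \textsc{Directed Feedback Vertex Set} cannot be solved in $O^*(1.059^k)$ time, and \textsc{Multicut} cannot be solved in $O^*(1.166^k)$ time, even in planar graphs.
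\end{abstract}

\section{Introduction}
Destroying all directed cycles of a graph and disconnecting prescribed pairs of vertices are two of the basic tasks in the study of graph cuts. Both are NP-hard~\cite{Karp,GVY}. Whether they are fixed-parameter tractable in the number of deletions was open for many years, and the positive answers~\cite{CLLOR,BDT,MR} supplied several of the standard tools of parameterized algorithms. This paper is about lower bounds on the running time of such algorithms. The two problems are as follows.

\defproblem{\textsc{Directed Feedback Vertex Set} (DFVS)}
{A directed graph $D$ and an integer $k$.}
{Is there a set $S$ of at most $k$ vertices such that $D-S$ has no directed cycle?}

\defproblem{\textsc{Edge Multicut}}
{An undirected graph $M$, a set of vertex pairs called \emph{requests}, and an integer $k$.}
{Is there a set $F$ of at most $k$ edges such that no connected component of $M-F$ contains both vertices of a request?}

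If arcs are deleted in the first problem, we get \textsc{Directed Feedback Arc Set} (DFAS). A vertex that occurs in a request is a \emph{terminal}, and if nonterminal vertices are deleted in the second problem, we get \textsc{Vertex Multicut}. We write \textsc{Multicut} when a statement applies to both versions.

Chen et al.~\cite{CLLOR} solved DFVS in $O^*(4^kk!)$ time.\footnote{The $O^*$-notation suppresses a polynomial in the input length. The degree of the polynomial may depend on the algorithm, but not on $k$.} Very recently, Lokshtanov, Ramanujan, and Saurabh~\cite{LRS} improved the bound to $O^*(2^{O(k\log^*k)})$. \textsc{Multicut} was shown to be fixed-parameter tractable by Bousquet, Daligault, and Thomass\'e~\cite{BDT} and by Marx and Razgon~\cite{MR}, and Chu et al.~\cite{Chu} solved it in $O^*(2^{O(k\log k)})$ time. For the lower bound, both problems generalize \textsc{Vertex Cover}, and so the Exponential Time Hypothesis (ETH) excludes $O^*(2^{o(k)})$-time algorithms for them~\cite{IPZ}.

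This lower bound has lost its basis. In October 2026, two preprints gave subexponential algorithms for 3-SAT~\cite{OpenAI,Claude}; see also the short proof by Gaspers~\cite{Gaspers}. Building on them, Kundu et al.~\cite{Kundu} obtained $O^*(2^{o(k)})$-time algorithms, some of them randomized, for a number of problems including \textsc{Vertex Cover} and undirected \textsc{Feedback Vertex Set}. Firbas and Sorge~\cite{FS} did the same for \textsc{Cluster Editing}. It is natural to ask whether DFVS and \textsc{Multicut} belong on this list. The weaker Satisfiability Hypothesis still excludes $O^*(2^{k^{1-\varepsilon}})$ time through the old reductions~\cite{SH}. These reductions pass through \textsc{Vertex Cover}, however, and so they can no longer exclude $O^*(2^{o(k)})$ time.

The hardness of finding a clique of size $K$ offers another starting point. The problem is $\Wone$-complete~\cite{DF}, and the algorithm of Ne\v{s}et\v{r}il and Poljak~\cite{NP} takes $n^{\omega K/3+O(1)}$ time for fixed $K$, where $\omega\ge2$ is the exponent of matrix multiplication. The \emph{Clique Hypothesis} states that the constant $\omega/3$ is optimal; see, e.g.,~\cite{ABV}. Molter~\cite{Molter} studies running-time lower bounds under the assumption $\FPT\ne\Wone$. The result closest to ours is in~\cite{Paths}, where a reduction from \textsc{Multicolored Clique} gives evidence against an $O^*(2^{o(k)})$-time algorithm for \textsc{Directed $k$-Path}. There, a clique vertex is chosen by walking down a binary tree, so that the choice costs only $O(\log n)$ in the parameter. We use the same general strategy. The parameter $K\log n$ for \textsc{Clique} was studied earlier by Hermelin et al.~\cite{HKSWW}.

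In this paper, we reduce $K$-\textsc{Clique} in polynomial time to DFVS and DFAS with $k=8K\lceil\log n\rceil$, and to \textsc{Multicut} in planar graphs with $k=K(3\lceil\log n\rceil+1)$. It follows that none of these problems can be solved in $O^*(2^{o(k)})$ time unless $\FPT=\Wone$. Under this assumption, the exponent of the algorithm in~\cite{LRS} is optimal up to the factor $\log^*k$. Because $k$ is linear in $K$ as well as in $\log n$, we get more. If one of the problems had an $O^*((1+\varepsilon)^k)$-time algorithm for every $\varepsilon>0$, even with a polynomial factor whose degree grows as $\varepsilon\to0$, then $K$-\textsc{Clique} would have exponent $o(K)$, and \textsc{Max-Cut} in arbitrary, possibly dense, graphs could be solved in $O(2^{\varepsilon n})$ time for every $\varepsilon>0$. Under the Clique Hypothesis, the base of the running time is at least $2^{1/12}>1.059$ for DFVS and DFAS, and at least $2^{2/9}>1.166$ for \textsc{Multicut}. To our knowledge, these are the first bounds that exclude $O^*(2^{o(k)})$ time for these problems under assumptions that have survived the refutation of ETH. The proofs do not use the refutation itself.

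The difficulty particular to deletion problems is that a solution gains nothing by keeping a path. If we offer it a binary tree, it can cut the tree near the root and choose no leaf. We construct gadgets in which every solution of minimum size has to leave a path from the root to some leaf intact. They use the familiar device of encoding a number by the position at which a long path is cut, and of coupling several such paths by arcs or requests~\cite{MR,CKPPW,PW}.

\section{Preliminaries}
Logarithms are binary, and $[N]=\{0,1,\dots,N-1\}$. An arc from $u$ to $v$ is written $u\to v$; its \emph{tail} is $u$ and its \emph{head} is $v$. In a directed graph, paths and cycles are always directed. A set of vertices or arcs that meets every cycle is a \emph{feedback vertex set} or a \emph{feedback arc set}, respectively. A set whose deletion separates every request is a \emph{multicut}.

An instance of \textsc{Clique} consists of a simple undirected graph $G$ with $n$ vertices and an integer $K$ with $2\le K\le n$. Throughout, $b=\lceil\log n\rceil$. Adding isolated vertices does not change the answer, so we assume that $V(G)=[2^b]$, where $2^b<2n$. For $x\in[2^b]$ and $0\le j\le b$, let
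\[
x^{(j)}=\lfloor x/2^{b-j}\rfloor
\]
be the number formed by the first $j$ bits of $x$. Thus $x^{(0)}=0$, $x^{(b)}=x$, and $x^{(j)}-2x^{(j-1)}\in\{0,1\}$ for $j\ge1$. Since $G$ has no loops, it has a $K$-clique if and only if there are $x_1,\dots,x_K\in[2^b]$ with $x_ix_{i'}\in E(G)$ for all $i<i'$.

As usual, a running time of $O^*(2^{o(k)})$ means $O^*(2^{k/s(k)})$ for a computable, nondecreasing and unbounded function $s$ with positive integer values. For fixed $K$, let $c_K$ be the infimum of the numbers $c$ such that $K$-\textsc{Clique} can be solved in $O(n^c)$ time. The \emph{clique exponent} is
\[
\kappa=\limsup_{K\to\infty}c_K/K.
\]
We have $\kappa\le\omega/3$ by~\cite{NP}, and the Clique Hypothesis gives $\kappa=\omega/3\ge2/3$. The next observation is the split-and-list reduction of Williams~\cite{Williams}. It shows that $\kappa>0$ as long as \textsc{Max-Cut} needs exponential time.

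\begin{observation}\label{obs:maxcut}
For every $\varepsilon>0$, \textsc{Max-Cut} on $n$ vertices can be solved in $O(2^{(\kappa+\varepsilon)n})$ time.
\end{observation}

To see this, fix $K\ge2$ with $c_K<(\kappa+\varepsilon/2)K$ and split the vertices into $K$ groups of size at most $\lceil n/K\rceil$. Charge each edge to one pair of groups whose union contains both its ends. For every pair, guess how many of the edges charged to it are cut; there are polynomially many guesses. Form a graph whose vertices are the 2-colorings of single groups, and join colorings of two different groups if they cut the guessed number of edges. This graph has $O(2^{n/K})$ vertices, and its $K$-cliques are the cuts that agree with the guess.

Let $\lambda$ be a positive integer. A \emph{reduction of rate $\lambda$} to a parameterized problem is a polynomial-time algorithm that maps each instance $(G,K)$ of \textsc{Clique} to an equivalent instance with parameter $k\le K(\lambda b+1)$. All our lower bounds are derived from the following lemma.

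\begin{lemma}\label{lem:transfer}
Suppose that there is a reduction of rate $\lambda$ to a problem $\Pi$.
\begin{enumerate}
\item[(a)] If $\Pi$ can be solved in $O^*(2^{o(k)})$ time, then $\FPT=\Wone$.
\item[(b)] If $\Pi$ can be solved in $O^*(a^k)$ time for a constant $a\ge1$, then $a\ge2^{\kappa/\lambda}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Run the reduction and then the assumed algorithm. Since $K\le n$, the time of the reduction and the polynomial factor of the algorithm are both $O(n^d)$ for a constant $d$ that does not depend on $K$.

For (a), let the algorithm take $O^*(2^{k/s(k)})$ time, and let $k_0(K)$ be the least integer with $s(k_0(K))\ge(\lambda+1)K$. We have $k\le(\lambda+1)Kb$. If $k\ge k_0(K)$, then $2^{k/s(k)}\le2^b<2n$. Otherwise $2^{k/s(k)}\le2^{k_0(K)}$. Hence \textsc{Clique} is solved in $O(2^{k_0(K)}n^{d+1})$ time. As \textsc{Clique} is $\Wone$-complete~\cite{DF}, this gives $\FPT=\Wone$.

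For (b), we have $a^k\le a^{(\lambda+1)K}n^{\lambda K\log a}$, because $b\le1+\log n$. Hence $c_K\le\lambda K\log a+d$ for every $K$, and so $\kappa\le\lambda\log a$.
\end{proof}

Our reductions are deterministic. The lower bounds therefore extend to randomized algorithms if the assumptions on \textsc{Clique} are made for randomized algorithms.

\section{The Reduction to Directed Feedback Vertex Set}\label{sec:dfvs}
This section gives a reduction of rate $8$ to DFVS. We begin with an outline, then build and analyze the main gadget, and finally combine $2K$ copies of it.

\subsection{The Framework}
The gadget is called a \emph{selector}. It contains a complete binary tree of depth $b$ directed away from a root $r$, with one leaf for each vertex of $G$. Its vertices other than $r$ are partitioned into $4b$ cycles, and the budget pays for exactly one deletion in each of them. We need two properties. First, every feedback vertex set within the budget leaves some leaf reachable from $r$. Second, for every leaf there is a feedback vertex set within the budget that leaves only this leaf reachable from $r$.

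Reversing every arc of a selector does not change its feedback vertex sets, and gives a gadget in which the selected leaf can reach $r$. Suppose that a selector and a reversed selector share their root. An arc from a leaf of the first to a leaf of the second then closes a cycle if both leaves are selected, and we will see that it is harmless otherwise. Any relation between the two choices can thus be enforced by adding arcs, at no cost in the budget. This is why the budget is proportional to $K$, although $\binom K2$ adjacencies have to be checked.

\subsection{The Selector}
The selector $A$ consists of the root $r$ and $b$ \emph{levels}. Fix $j\in\{1,\dots,b\}$ and put $N_j=2^{j-1}$. Level $j$ has the following four vertex-disjoint \emph{basic cycles}:
\begin{itemize}
\item the \emph{control cycle} $h^j_{-1}\to h^j_0\to\dots\to h^j_{N_j}\to h^j_{-1}$;
\item for each $\sigma\in\{0,1\}$, the \emph{gate cycle} $q^j_{\sigma,-1}\to q^j_{\sigma,0}\to\dots\to q^j_{\sigma,N_j}\to q^j_{\sigma,-1}$;
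\item the \emph{switch} $t^j_0\to t^j_1\to t^j_0$.
\end{itemize}
The nodes of the binary tree are among these vertices. We give them second names:
\[
p_{0,0}=r,\qquad p_{j,2\alpha+\sigma}=q^j_{\sigma,\alpha}\quad\text{for }\alpha\in[N_j]\text{ and }\sigma\in\{0,1\}.
\]
For every level $j$, every $\alpha\in[N_j]$ and every $\sigma\in\{0,1\}$, we add
\begin{itemize}
\item the \emph{entry arcs} $p_{j-1,\alpha}\to h^j_\alpha$ and $p_{j-1,\alpha}\to q^j_{\sigma,\alpha}$;
\item the \emph{shift arc} $h^j_{\alpha-1}\to q^j_{\sigma,\alpha+1}$.
\end{itemize}
Finally, for every level $j$, we add
\begin{itemize}
\item the \emph{return arcs} $h^j_{N_j}\to r$ and, for both values of $\sigma$, $q^j_{\sigma,N_j}\to t^j_\sigma$ and $t^j_\sigma\to h^j_{-1}$.
\end{itemize}
This completes $A$, which has $O(2^b)$ vertices and arcs. One level is shown in Figure~\ref{fig:level}. The vertices $p_{b,x}$ with $x\in[2^b]$ are the \emph{leaves}. The entry arcs contain the path
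\[
T_x:\quad r=p_{0,x^{(0)}}\to p_{1,x^{(1)}}\to\dots\to p_{b,x^{(b)}}=p_{b,x},
\]
which we call the \emph{trace} of $x$. When the level is fixed, we omit the superscript $j$ and write $N$ for $N_j$.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[x=1.35cm,y=1.15cm,>=latex,font=\footnotesize,
  v/.style={circle,draw,minimum size=3.4mm,inner sep=0pt}]
\foreach \x [evaluate=\x as \lab using int(\x-1)] in {0,...,5}{
  \node[v] (a\x) at (\x,1) {};
  \node[v] (h\x) at (\x,0) {};
  \node[v] (b\x) at (\x,-1) {};
  \node at (\x,-1.9) {$\lab$};}
\foreach \x [evaluate=\x as \y using int(\x+1)] in {0,...,4}{
  \draw[->] (a\x)--(a\y); \draw[->] (h\x)--(h\y); \draw[->] (b\x)--(b\y);}
\foreach \x [evaluate=\x as \y using int(\x+2)] in {0,...,3}{
  \draw[->,gray] (h\x)--(a\y); \draw[->,gray] (h\x)--(b\y);}
\node[v,label=right:{$t_0$}] (t0) at (6,0.5) {};
\node[v,fill=black,label=right:{$t_1$}] (t1) at (6,-0.5) {};
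\draw[->] (t0) to[bend left=20] (t1);
\draw[->] (t1) to[bend left=20] (t0);
\draw[->] (a5)--(t0); \draw[->] (b5)--(t1);
\draw[->,rounded corners] (t0)--(6,1.5)--(-0.7,1.5)--(-0.7,0.3)--(h0);
\draw[->,rounded corners] (t1)--(6,-1.5)--(-0.7,-1.5)--(-0.7,-0.3)--(h0);
\node[v,fill=black] at (2,0) {};
\node[v,fill=black] at (3,1) {};
\node[v,fill=black] at (2,-1) {};
\node[v,fill=blue!40] at (2,1) {};
\node at (-1.3,1) {$q_{0,\cdot}$};
\node at (-1.3,0) {$h_{\cdot}$};
\node at (-1.3,-1) {$q_{1,\cdot}$};
\node at (-1.3,-1.9) {index};
\end{tikzpicture}
\caption{Level $3$ of the selector, with the shift arcs in gray. The entry arcs, the arc to $r$, and the arcs that close the three long cycles are not drawn. The black vertices are those deleted in Lemma~\ref{lem:select} when $\alpha=1$ and $\sigma=0$. The trace passes through the shaded vertex.}
\label{fig:level}
\end{figure}

The first property is proved by following the trace. When it arrives at a level, it pushes the deletion on the control cycle forward. This in turn pushes the deletion on one of the gate cycles past a child of the current tree node.

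\begin{lemma}\label{lem:forced}
Let $S$ be a feedback vertex set of $A$ that avoids $r$ and contains exactly one vertex of each basic cycle. Then $S$ is disjoint from $T_x$ for some $x\in[2^b]$.
\end{lemma}
\begin{proof}
We show by induction on $j$ that the tree path from $r$ to some node of depth $j$ avoids $S$. This holds for $j=0$. Let $j\ge1$, and let $P$ be a tree path from $r$ to $p_{j-1,\alpha}$ that avoids $S$. Note that $P$ has no vertex in level $j$.

The path $P$ and the path
\[
p_{j-1,\alpha}\to h_\alpha\to h_{\alpha+1}\to\dots\to h_N\to r
\]
through level $j$ form a cycle. Hence the unique vertex of $S$ on the control cycle is one of $h_\alpha,\dots,h_N$, and none of $h_{-1},\dots,h_{\alpha-1}$ is in $S$. Let $t_\sigma$ be the vertex of the switch that is not in $S$, and consider the cycle
\[
t_\sigma\to h_{-1}\to\dots\to h_{\alpha-1}\to q_{\sigma,\alpha+1}\to\dots\to q_{\sigma,N}\to t_\sigma .
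\]
It can meet $S$ only in one of $q_{\sigma,\alpha+1},\dots,q_{\sigma,N}$. Since $S$ has just one vertex on this gate cycle, $q_{\sigma,\alpha}\notin S$. This vertex is the child $p_{j,2\alpha+\sigma}$ of $p_{j-1,\alpha}$, so it extends $P$.
\end{proof}

The second property is needed in a slightly stronger form.

\begin{lemma}\label{lem:select}
For every $x\in[2^b]$ there is a set $S_x$ of $4b$ vertices, disjoint from $T_x$, such that
\begin{enumerate}
\item[(i)] every arc of $A-S_x$ whose tail lies on $T_x$ is an arc of $T_x$, and
\item[(ii)] $A-S_x-V(T_x)$ is acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
For level $j$, put $\alpha=x^{(j-1)}$, $\sigma=x^{(j)}-2\alpha$ and $\bar\sigma=1-\sigma$. The vertex of $T_x$ in this level is $q_{\sigma,\alpha}$. We put the following four vertices of the level into $S_x$:
\[
h_\alpha,\qquad q_{\sigma,\alpha+1},\qquad q_{\bar\sigma,\alpha},\qquad t_{\bar\sigma}.
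\]

An arc that leaves a tree node is either an entry arc or an arc of a gate cycle. The entry arcs leaving $p_{j-1,\alpha}$ end in $h_\alpha$, $q_{\bar\sigma,\alpha}$ and $q_{\sigma,\alpha}$. The first two of these vertices are deleted, and the third is the next vertex of $T_x$. Since $\alpha<N$, the successor of $q_{\sigma,\alpha}$ on its gate cycle is $q_{\sigma,\alpha+1}$, which is deleted. This proves (i).

The root lies on $T_x$. In $A-S_x-V(T_x)$, therefore, every arc between different levels is an entry arc and leads from a level to the next one. It remains to show that each level is acyclic. Table~\ref{tab:pieces} partitions the remaining vertices of a level into six paths, the second of which may be empty.

\begin{table}[htbp]
\centering
\begin{tabular}{cll}
\toprule
path & vertices & other arcs of the level lead to\\
\midrule
1 & $h_{\alpha+1},\dots,h_N$ & paths 2, 4 and 6\\
2 & $q_{\sigma,\alpha+2},\dots,q_{\sigma,N}$ & paths 3 and 5\\
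3 & $t_\sigma$ & path 4\\
4 & $h_{-1},\dots,h_{\alpha-1}$ & paths 5 and 6\\
5 & $q_{\sigma,-1},\dots,q_{\sigma,\alpha-1}$ & none\\
6 & $q_{\bar\sigma,\alpha+1},\dots,q_{\bar\sigma,N},q_{\bar\sigma,-1},\dots,q_{\bar\sigma,\alpha-1}$ & none\\
\bottomrule
\end{tabular}
\caption{A topological order of one level of $A-S_x-V(T_x)$.}
\label{tab:pieces}
\end{table}

We check the arcs that do not belong to these paths. The arc $h_N\to h_{-1}$ leads from path 1 to path 4. If $q_{\sigma,N}$ is not deleted, its two outgoing arcs lead from path 2 to paths 3 and 5. The arc $t_\sigma\to h_{-1}$ leads from path 3 to path 4. A shift arc increases the index by $2$. One that starts on path 1 therefore ends on path 2 or 6. One that starts on path 4 has a head of index at most $\alpha+1$, so it cannot end on path 2, and must end on path 5 or 6. Every other arc of the level has lost an endpoint. All arcs between the paths thus go to a path with a larger number, which proves (ii).
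\end{proof}

\subsection{The Correctness and the Lower Bound}
Given $(G,K)$, take $K$ copies $A^+_1,\dots,A^+_K$ of $A$, and $K$ copies $A^-_1,\dots,A^-_K$ of $A$ with all arcs reversed. Identify their $2K$ roots into a single vertex $r$. Write $\ell^+_i(x)$ and $\ell^-_i(x)$ for the leaf $p_{b,x}$ of $A^+_i$ and of $A^-_i$, respectively. For $1\le i\le i'\le K$ and $x,y\in[2^b]$, add the \emph{conflict arc}
\[
\ell^+_i(x)\to\ell^-_{i'}(y)\qquad\text{if $i=i'$ and $x\ne y$, or if $i<i'$ and $xy\notin E(G)$.}
\]
Call the resulting graph $D$, and set $k=8Kb$. The graph has $O(Kn)$ vertices and $O(K^2n^2)$ arcs, and can be built in polynomial time.

\begin{lemma}\label{lem:dfvs}
The graph $D$ has a feedback vertex set of size at most $8Kb$ if and only if $G$ has a $K$-clique.
\end{lemma}
\begin{proof}
Let $S$ be a feedback vertex set of size at most $8Kb$. The $2K$ copies contain $8Kb$ vertex-disjoint basic cycles, none of which contains $r$. Hence $S$ has exactly one vertex in each of them, and $r\notin S$. The restriction of $S$ to a copy is a feedback vertex set of that copy and of its reversal. By Lemma~\ref{lem:forced}, for every $i$ there are $x_i$ and $y_i$ such that $A^+_i-S$ has a path from $r$ to $\ell^+_i(x_i)$ and $A^-_i-S$ has a path from $\ell^-_i(y_i)$ to $r$. A conflict arc $\ell^+_i(x_i)\to\ell^-_{i'}(y_{i'})$ would complete a cycle in $D-S$, so there is no such arc. For $i=i'$ this gives $x_i=y_i$. For $i<i'$ it then gives $x_ix_{i'}\in E(G)$. Thus $G$ has a $K$-clique.

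Conversely, let $x_1,\dots,x_K$ form a clique. Let $S$ consist of the copies of $S_{x_i}$ in $A^+_i$ and in $A^-_i$, for all $i$. Then $|S|=8Kb$. Let $W^+$ consist of the vertices other than $r$ on the traces $T_{x_i}$ in the copies $A^+_i$. Let $U^+$ consist of the vertices of these copies that are not in $S\cup W^+\cup\{r\}$. Define $W^-$ and $U^-$ in the same way for the copies $A^-_i$. We claim that no arc of $D-S$ goes backward in the sequence
\[
U^+,\quad W^-,\quad\{r\},\quad W^+,\quad U^- .
\]
By Lemma~\ref{lem:select}(i), an arc of $A^+_i-S$ either has its tail in $U^+$ or is an arc of the trace, directed away from $r$. Symmetrically, an arc of $A^-_i-S$ either has its head in $U^-$ or is an arc of the reversed trace, directed toward $r$. None of these arcs goes backward. A conflict arc leads from $U^+\cup W^+$ to $W^-\cup U^-$, so it goes backward only if it leads from $W^+$ to $W^-$. It would then be an arc $\ell^+_i(x_i)\to\ell^-_{i'}(x_{i'})$, and no such arc exists because the $x_i$ form a clique. This proves the claim.

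Every cycle of $D-S$ therefore lies within one of the five sets. The sets $U^+$ and $U^-$ induce acyclic graphs by Lemma~\ref{lem:select}(ii), and $W^+$ and $W^-$ induce disjoint unions of paths. Hence $D-S$ is acyclic.
\end{proof}

A standard splitting of vertices transfers the reduction to DFAS and bounds the degrees at the same time. We call a directed graph \emph{subcubic} if each vertex is incident with at most three arcs.

\begin{lemma}\label{lem:split}
From $D$ one can construct in polynomial time a subcubic directed graph $D'$ such that a minimum feedback vertex set of $D$, a minimum feedback arc set of $D'$, and a minimum feedback vertex set of $D'$ all have the same size.
\end{lemma}
\begin{proof}
Every vertex $v$ of $D$ has in-degree $d^-\ge1$ and out-degree $d^+\ge1$. Replace $v$ by a path $P_v$ on $d^-+d^+$ vertices. Attach one incoming arc of $v$ to each of the first $d^-$ vertices, and one outgoing arc to each of the last $d^+$ vertices. Let $e_v$ be the arc of $P_v$ between these two groups. The resulting graph $D'$ is subcubic, and every cycle of $D'$ that meets $P_v$ uses $e_v$.

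A cycle of $D'$ projects to a closed walk of $D$. Hence, if $S$ is a feedback vertex set of $D$, then $\{e_v:v\in S\}$ is a feedback arc set of $D'$. The tails of the arcs in a feedback arc set of $D'$ form a feedback vertex set of $D'$. Finally, a cycle $C$ of $D$ lifts to a cycle of $D'$ that meets only paths $P_v$ with $v\in V(C)$. Hence, if $S'$ is a feedback vertex set of $D'$, then $\{v:V(P_v)\cap S'\ne\emptyset\}$ is a feedback vertex set of $D$. None of the three steps increases the size.
\end{proof}

Lemmas~\ref{lem:dfvs} and~\ref{lem:split} give reductions of rate $8$ to DFVS and DFAS in subcubic graphs. Applying Lemma~\ref{lem:transfer}, we obtain our first result.

\begin{theorem}\label{thm:dfvs}
Unless $\FPT=\Wone$, neither \textsc{Directed Feedback Vertex Set} nor \textsc{Directed Feedback Arc Set} can be solved in $O^*(2^{o(k)})$ time, even in subcubic directed graphs. If one of them can be solved in these graphs in $O^*(a^k)$ time with $a\ge1$, then $a\ge2^{\kappa/8}$. In particular, $a\ge2^{1/12}>1.059$ under the Clique Hypothesis.
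\end{theorem}

\section{The Reduction to Multicut}\label{sec:multicut}
We now turn to undirected graphs. We again use selectors with a common root, and requests between leaves take the place of the conflict arcs. Connectivity is symmetric, so one selector for each clique vertex suffices. The selector itself has to be redesigned, because the trace must now be cut off from all the other vertices of the gadget.

\subsection{The Undirected Selector}
The selector $B$ has tree nodes $p_{j,\alpha}$ for $0\le j\le b$ and $\alpha\in[2^j]$, with root $r=p_{0,0}$ and leaves $p_{b,x}$. It also has vertices $m_0,m_1,\dots,m_{2^b}$, and we write $R=m_0$ and $L=m_{2^b}$. The edges are of two kinds.
\begin{itemize}
\item For every $x\in[2^b]$, the vertices $m_x$ and $m_{x+1}$ are joined by $b+1$ paths of length two, each with a new middle vertex. These paths form \emph{bundle $x$}.
\item For every $j\in\{1,\dots,b\}$, there is a \emph{level path} $P_j$. It starts at $L$, visits the three vertices $p_{j,2\alpha}$, $p_{j-1,\alpha}$, $p_{j,2\alpha+1}$ for $\alpha=0,1,\dots,2^{j-1}-1$ in turn, and ends at $R$.
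\end{itemize}
For example, $P_2$ is the path $L,\,p_{2,0},\,p_{1,0},\,p_{2,1},\,p_{2,2},\,p_{1,1},\,p_{2,3},\,R$. The bundles and the level paths are pairwise edge-disjoint, and $B$ has $O(b2^b)$ vertices and edges.

The path $P_j$ contains all edges of the binary tree between depths $j-1$ and $j$. Its other edges join consecutive nodes of depth $j$, or join the first of these nodes to $L$ and the last to $R$. It follows that $B$ is planar. Indeed, draw the tree with the root on top and one row for each depth, put $L$ to its left and $R$ to its right, and draw the chain of bundles below the last row.

For $x\in[2^b]$ and $1\le j\le b$, let $e_j(x)$ be the edge between $p_{j-1,x^{(j-1)}}$ and $p_{j,x^{(j)}}$. The edges $e_1(x),\dots,e_b(x)$ form the trace $T_x$ from $r$ to $p_{b,x}$. Order the vertices of $P_j$ from $L$ to $R$, and let $u_j(x)$ and $w_j(x)$ be the earlier and the later end of $e_j(x)$. The tree edges appear on $P_j$ in the order of their ends at depth $j$, which gives the following.

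\begin{observation}\label{obs:monotone}
If $x\le y$, then $u_j(x)$ is not later than $u_j(y)$ on $P_j$, and $w_j(x)$ is not later than $w_j(y)$.
\end{observation}

The requests of $B$ are $\{L,R\}$ and, for all $x\in[2^b]$ and $1\le j\le b$,
\[
\{m_{x+1},u_j(x)\}\qquad\text{and}\qquad\{m_x,w_j(x)\}.
\]
The next two lemmas are the counterparts of Lemmas~\ref{lem:forced} and~\ref{lem:select}.

\begin{lemma}\label{lem:uforced}
Every edge multicut $F$ of $B$ has at least $3b+1$ edges. If it has exactly $3b+1$ edges, then it contains no edge of $T_x$ for some $x\in[2^b]$.
\end{lemma}
\begin{proof}
Call a bundle \emph{broken} if each of its $b+1$ paths contains an edge of $F$. Because of the request $\{L,R\}$, some bundle is broken and every level path contains an edge of $F$. If two bundles are broken, then $|F|\ge2(b+1)+b>3b+1$.

Suppose that only bundle $x$ is broken. In $B-F$, the vertex $m_{x+1}$ is then connected to $L$, and $m_x$ is connected to $R$. For each $j$, the request $\{m_{x+1},u_j(x)\}$ forces an edge of $F$ on the subpath of $P_j$ from $L$ to $u_j(x)$. The request $\{m_x,w_j(x)\}$ forces another on the subpath from $w_j(x)$ to $R$. Together with the edges in bundle $x$, this accounts for $3b+1$ distinct edges of $F$. None of them is one of the edges $e_j(x)$, and both statements follow.
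\end{proof}

\begin{lemma}\label{lem:uselect}
For every $x\in[2^b]$, there is an edge multicut $F_x$ of $B$ with $3b+1$ edges such that $V(T_x)$ is the vertex set of a connected component of $B-F_x$.
\end{lemma}
\begin{proof}
Let $F_x$ consist of the $b+1$ edges of bundle $x$ that are incident with $m_x$ and, for each $j$, the edges immediately before and after $e_j(x)$ on $P_j$. We divide the vertices outside $T_x$ into two classes. The \emph{left} vertices are the nodes $p_{j,\alpha}$ with $\alpha<x^{(j)}$, the vertices $m_y$ with $y>x$, and the middle vertices of the bundles $y\ge x$. All others are \emph{right} vertices. In particular, $L$ is left and $R$ is right.

Consider a vertex of $P_j$ other than $L$ that is earlier than $u_j(x)$. Either it belongs to a triple $p_{j,2\alpha},p_{j-1,\alpha},p_{j,2\alpha+1}$ with $\alpha<x^{(j-1)}$, or $x^{(j)}$ is odd and the vertex is $p_{j,x^{(j)}-1}$. In both cases it is left. Symmetrically, every vertex later than $w_j(x)$ is right. Hence every edge of $P_j-F_x$ other than $e_j(x)$ joins two left or two right vertices. The same holds for the remaining edges of the bundles. Thus $B-F_x$ has no edge between any two of the three sets formed by the left vertices, the right vertices, and $V(T_x)$. As no edge of $T_x$ is deleted, $V(T_x)$ is a component.

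It remains to check that no request lies within one of the three sets. This is clear for $\{L,R\}$. For the other requests we use Observation~\ref{obs:monotone}. Consider $\{m_{y+1},u_j(y)\}$. If $y\ge x$, then $m_{y+1}$ is left, while $u_j(y)$ is not earlier than $u_j(x)$ and so is not left. If $y<x$, then $m_{y+1}$ is right, while $u_j(y)$ is not later than $u_j(x)$ and so is not right. Now consider $\{m_y,w_j(y)\}$. If $y\le x$, then $m_y$ is right, while $w_j(y)$ is not later than $w_j(x)$ and so is not right. If $y>x$, then $m_y$ is left, while $w_j(y)$ is not earlier than $w_j(x)$ and so is not left.
\end{proof}

\subsection{The Correctness and the Lower Bound}
Given $(G,K)$, take $K$ copies $B_1,\dots,B_K$ of $B$, each with its requests, and identify their roots into a single vertex $r$. The resulting graph $M$ is planar, since it consists of planar graphs that share one vertex. Write $\ell_i(x)$ for the leaf $p_{b,x}$ of $B_i$. Add the \emph{conflict request}
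\[
\{\ell_i(x),\ell_{i'}(y)\}\qquad\text{for all $i<i'$ and all $x,y\in[2^b]$ with $xy\notin E(G)$,}
\]
and set $k=K(3b+1)$. The instance has $O(Kn\log n)$ vertices and $O(K^2n^2)$ requests, and can be built in polynomial time.

\begin{lemma}\label{lem:multicut}
The graph $M$ has an edge multicut of size at most $K(3b+1)$ if and only if $G$ has a $K$-clique.
\end{lemma}
\begin{proof}
Let $F$ be an edge multicut of size at most $K(3b+1)$. Its restriction to each $B_i$ is a multicut of $B_i$, and the copies are edge-disjoint. By Lemma~\ref{lem:uforced}, each restriction has exactly $3b+1$ edges, and some leaf $\ell_i(x_i)$ is connected to $r$ in $B_i-F$. These $K$ leaves lie in one component of $M-F$, so no two of them form a conflict request. Hence $x_ix_{i'}\in E(G)$ for all $i<i'$.

Conversely, let $x_1,\dots,x_K$ form a clique, and delete $F_{x_i}$ from $B_i$ for every $i$. The copies meet only in $r$. A path between two vertices of $B_i$ therefore stays inside $B_i$, and the requests of $B_i$ are separated by Lemma~\ref{lem:uselect}. A path between leaves of different copies passes through $r$. By the same lemma, the only leaf of $B_i$ that is still connected to $r$ is $\ell_i(x_i)$. No two of these leaves form a request, so all conflict requests are separated as well.
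\end{proof}

To pass to \textsc{Vertex Multicut}, subdivide every edge of $M$. Add an isolated vertex $z$ and the request $\{z,v\}$ for every original vertex $v$. These requests are always separated, and their only effect is to make the subdivision vertices the only nonterminals. The vertex multicuts of the new graph thus correspond exactly to the edge multicuts of $M$, and the new graph is planar. We have reductions of rate $3$ to both versions, and Lemma~\ref{lem:transfer} gives our second result.

\begin{theorem}\label{thm:multicut}
Unless $\FPT=\Wone$, neither \textsc{Edge Multicut} nor \textsc{Vertex Multicut} can be solved in $O^*(2^{o(k)})$ time, even in planar graphs. If one of them can be solved in planar graphs in $O^*(a^k)$ time with $a\ge1$, then $a\ge2^{\kappa/3}$. In particular, $a\ge2^{2/9}>1.166$ under the Clique Hypothesis.
\end{theorem}

In general graphs, the same bounds hold for the variant of \textsc{Vertex Multicut} in which terminals may be deleted. In the instance above, replace each terminal by $k+1$ copies with the same neighbors, and each request by all pairs of copies of its two vertices. A set of $k$ vertices spares a copy of every terminal, so deleting terminals does not help.

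\section{Conclusion and Discussion}
Under ETH, DFVS and \textsc{Multicut} inherited their lower bounds from \textsc{Vertex Cover}. \textsc{Vertex Cover} now has a subexponential parameterized algorithm, and we have shown that the two cut problems do not follow it unless $\FPT=\Wone$. The reason is that $O(b)$ deletions can be forced to single out one of $2^b$ vertices, after which arbitrary pairwise constraints on the selected vertices cost nothing. The bounds carry over to every problem that contains DFVS with the same parameter, such as \textsc{Directed Subset Feedback Vertex Set}.

We do not know whether the rates $8$ and $3$ are the best possible, and smaller rates would give larger bases in Theorems~\ref{thm:dfvs} and~\ref{thm:multicut}. We also do not know whether the assumption is necessary, that is, whether $\FPT=\Wone$ would give $O^*(2^{o(k)})$-time algorithms for these problems. Finally, our selectors do not appear to work for \textsc{Directed Multiway Cut}, where every pair of terminals has to be separated. It would be interesting to find a reduction of constant rate to that problem.

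\end{document}
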